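\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\ns{{\rm ns}}

\title[The Tate conjecture for random surfaces]{The Tate conjecture for a positive proportion of smooth surfaces in $\P^3$ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study the zeta functions of smooth surfaces in $\P^3$ over a fixed finite field $\F_q$ as the degree grows. We show that a positive proportion of these surfaces have Picard number one and satisfy the Tate conjecture, provided that the characteristic $p$ exceeds an absolute constant. The main tool is a vanishing theorem for the twisted cohomology of the space of smooth surfaces, in a range proportional to its dimension.

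Let $S_d$ be the space of forms of degree $d$ in four variables, of dimension $N=\binom{d+3}{3}$. Let $S_d^\ns$ be the set of $F$ for which the surface $X_F:F=0$ is smooth, and write $\langle\,\cdot\,\rangle$ for the average over $S_d^\ns(\F_q)$. Frobenius acts on the primitive part of $H^2(X_{F,\overline\F_q},\Q_\ell(1))$ by an orthogonal matrix $\Theta_F$ of size $\mu=d^3-4d^2+6d-3$, with eigenvalues on the unit circle. Put
\[L_F(u)=\det(1-u\Theta_F)=\sum_b(-1)^be_b(F)u^b,\qquad \frac1{L_F(u)}=\sum_a h_a(F)u^a.\]

\begin{theorem}\label{main}
There are absolute constants $c_0>0$ and $p_0$ such that, for every finite field $\F_q$ of characteristic $p\ge p_0$,
\[\liminf_{d\to\infty}\frac{\#\{F\in S_d^\ns(\F_q);\ L_F(1)\ne0\}}{\#S_d^\ns(\F_q)}\ge c_0.\]
For each $F$ counted here, the surface $X_F/\F_q$ has Picard number one, satisfies the Tate conjecture, and has finite Brauer group.
\end{theorem}

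The last sentence is a consequence of $L_F(1)\neq0$. In that case the hyperplane class spans the Frobenius invariants of $H^2(1)$, which is the Tate conjecture for $X_F/\F_q$, and finiteness of the Brauer group follows by \cite{Ta,Mil}.

Let us explain what one should expect. The Katz--Sarnak model for $\Theta_F$ is a Haar random element of $O(\mu)$. In that model $L_F(1)\ne0$ with probability $1/2$, and $e_bh_a$ has mean zero whenever $b>a$. A sieve over closed points can only test such predictions for small $a+b$, whereas $L_F(1)$ involves all the $e_b$. We reach the remaining coefficients through the following theorem, in which $\mathcal V$ is the $\Q_3$-local system with fibres $H^2(X_F)$.

\begin{theorem}\label{vanish}
For every $\varepsilon>0$ there are $c>0$ and $p_1$ with the following property. If $p\ge p_1$, $d$ is large and $b-a\ge\varepsilon d^3$, then
\[H^i\big((S_d^\ns/\mathbb G_m)_{\overline\F_p},\ \textstyle\bigwedge^b\mathcal V\otimes\Sym^a\mathcal V\big)=0\qquad\text{for } i<cd^3.\]
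\end{theorem}

\begin{corollary}\label{coeff}
For every $\varepsilon>0$ there are $c>0$ and $p_1$ such that $|\langle e_bh_a\rangle|\le q^{-cd^3}$ whenever $p\ge p_1$, $d$ is large and $b-a\ge\varepsilon d^3$. In particular, taking $b=\mu$ and $a=0$, the sign $\det(-\Theta_F)$ of the functional equation is equidistributed.
\end{corollary}

\begin{remark}
A negative sign forces $L_F(1)=0$, so $c_0\le 1/2$. We do not obtain the expected value $1/2$, and our $c_0$ is small. We also do not treat small characteristic, or plane curves. The latter are excluded because Lemma \ref{local}(b) depends on the local monodromy being generated by reflections.
\end{remark}

\subsection*{Some related work}
Bucur, David, Feigon and Lal\'in \cite{BDFL} found the distribution of the number of points on smooth plane curves for fixed $q$ and growing degree, using Poonen's sieve \cite{Po}. When the degree is fixed and $q\to\infty$, the statistics of $\Theta_F$ follow from Deligne's equidistribution theorem \cite{KS}, and de Jong and Katz \cite{dJK} applied this to Picard numbers and the Tate conjecture. For fixed $q$ one can bound the Picard numbers of individual surfaces by computation \cite{AKR}. The Tate conjecture is known for $d\le4$ and for special surfaces of higher degree. We know of no earlier proof for a positive proportion of surfaces of large degree. The analogous statement for the conjecture of Birch and Swinnerton-Dyer over $\Q$ is due to Bhargava and Shankar \cite{BS}, whose method is descent.

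The plan of deducing averages of $L$-functions from the vanishing of twisted cohomology appears in Sawin \cite{Sw}. It was carried out for hyperelliptic curves in \cite{BDPW,MPPRW}; see also \cite{Ma,SS}. These works concern families indexed by divisors or characters on a line. For hypersurfaces, Tommasi's stability theorem \cite{To} has a range of order $d$, and we need a range of order $d^3$. Section \ref{secdwork} adapts Bombieri's total degree bound \cite{Bo}; symmetric and exterior powers of Dwork operators are studied in \cite{HS}. The two lemmas of Section \ref{secpoints} are related to \cite{CP} and \cite{Ba} respectively. The inequality used in Section \ref{secnv} is a weak form of Julia's lemma.

\section{Degenerating the surface}\label{secdeg}

In this section we prove Theorem \ref{vanish}. The weak Lefschetz theorem reduces it to a statement about stalks along a linear system of surfaces with many prescribed singular points. Many of these points will each contribute one degree of vanishing. The difficulty is that the linear system also contains very singular surfaces, and we must show that their other singularities cannot undo this.

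We work over $\overline\F_p$ with $p>3$ and with coefficients $\Lambda=\F_3$, extended by the $p$-th roots of unity when we take Fourier transforms. Let $V$ be the local system $H^2(X_F,\Lambda)$. We write $j$ for the inclusion of the complement of a discriminant, $D$ for Verdier duality, and $K^*=R\mathcal Hom(K,\Lambda)$. We use three known results.

\begin{enumerate}
\item[(A)] The singular support $SS$ of a perverse sheaf is the union of those of its simple constituents. It satisfies the usual bounds under smooth pullback and proper pushforward \cite[1.4, 2.2]{Be}.
\item[(B)] If $SS(K)$ and $SS(K')$ meet only in the zero section, then $D(K\otimes K')=K^*\otimes DK'$ and $SS(K\otimes K')\subset SS(K)+SS(K')$ \cite[\S2]{Sa}.
\item[(C)] (Tougeron's lemma.) Let $\mathcal O$ be a strict henselization of $B\times\A^3$, with $B$ smooth. Let $f\in\mathcal O$, and let $\Jac(f)$ be the ideal of its three partial derivatives, assumed proper. If $f'\equiv f\bmod\Jac(f)^3$, then a $B$-automorphism of $\mathcal O$ takes $f$ to $f'$.
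\end{enumerate}
For (C), substitute $x_i+\sum_kc_{ik}\partial_kf$ for $x_i$ and solve for the $c_{ik}$ by Hensel's lemma.

\subsection{One singular point}
Fix an odd $m\ge5$, and put
\[g_0=x_1^{m-2}+x_2^{m-1}+x_3^m,\qquad\kappa=(m-1)(m-2)(m-3),\qquad m'=6\kappa.\]
Regard $J=S_{m'}$ as the space of polynomials of degree at most $m'$ in $x_1,x_2,x_3$. Let $Y\subset J$ consist of those with $m$-jet $g_0$ at the origin. For $p>m$, each $g\in Y$ is semi-quasihomogeneous at the origin, with Jacobian ideal of colength $\kappa$.

\begin{lemma}\label{local}
For $p$ large in terms of $m$, there is a dense open $Y^\circ\subset Y$ such that the following hold on the strict henselization of $J$ at any $g\in Y^\circ$.
\begin{enumerate}
\item[(a)] The surface $X_g$ is singular only at the origin and is a $\Lambda$-homology manifold. There is an orthogonal decomposition $V=H^2(X_g)\oplus M$, with $H^2(X_g)$ constant and $M$ of rank $\kappa$.
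\item[(b)] The local system $E=\bigwedge^bM\otimes\Sym^aM$ has no invariants if $b>a$.
\item[(c)] For all $a$ and $b$, every covector in $SS(j_!E^\vee)_g$ factors through the $m$-jet at the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $g$ be a general complex point of $Y$. By Bertini's theorem $X_g$ is singular only at the origin. The singularity has the topological type of $g_0$, whose link is an integral homology sphere because the exponents are pairwise coprime \cite{Mi}. So $X_g$ is a homology manifold, and the Milnor lattice is unimodular. This lattice has rank $\kappa$ and is spanned by vanishing cycles. This gives (a), and shows that $H^2(X_g)$ is the whole space of invariants. These are statements about constructible sheaves and maps between them. By generic base change they hold on a dense open subset of $Y$ over $\Z$, and so in all large characteristics.

(b) By purity of the branch locus, the local fundamental group is generated by the inertia groups along the discriminant. By the Picard--Lefschetz formula these act through reflections. The invariants are the vectors orthogonal to all the roots, so the roots span $M$.

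An invariant in $E$ is an equivariant alternating $b$-form $\omega$ on $M$ with values in $\Sym^aM$. Let $v_1,\dots,v_b$ be independent roots. The reflection in $v_i$ changes the sign of $\omega(v_1,\dots,v_b)$ and acts trivially modulo $v_i$. So $\omega(v_1,\dots,v_b)$ is divisible by each $v_i$, and hence by their product. It therefore vanishes if $a<b$.

(c) Let $\varpi$ be the finite \'etale cover of $S_{m'}^\ns$ over $\Z[1/3]$ that trivializes $V$. Near $g$, every simple subquotient of $E^\vee$ occurs in $\varpi_*\Lambda$. By (A) it is enough to treat $j_!\varpi_*\Lambda$.

Over $\Q$, extend $\varpi$ to a proper map from a smooth variety to $J$, with simple normal crossings boundary, and spread this out. Then $j_!\varpi_*\Lambda$ is an iterated extension of shifts of the complexes $R\varpi_*\Lambda_W$, where $W$ runs over the closed strata. By (A), a covector in its singular support at $g$ annihilates $d\varpi(T_wW)$ for some $W$ and some $w\in W$ above $g$. In characteristic zero, generic smoothness shows that all these subspaces contain $T_gY$ when $g\in Y$ is general. This condition is constructible, so it too spreads out.
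\end{proof}

\subsection{Many singular points}
Let $n=\lfloor d/(m+6)\rfloor$ and $h=\lfloor\delta d\rfloor$, where $\delta>0$ is small. Choose a general set $T$ of $n^3$ points of $\A^3$.

Consider a grid cut out by polynomials $A_1(x_1),A_2(x_2),A_3(x_3)$ of degree $s$. Modulo $(A_1,A_2,A_3)^{k+1}$, every polynomial is congruent to one of degree at most $(k+3)s$. So the $k$-jets at the grid points are independent in that degree. By semicontinuity, $T$ has the first two of the following properties, for some $c_1=c_1(m)>0$. The third holds because $T$ is general.
\begin{enumerate}
\item[(T1)] The $m$-jets at the points of $T$ are independent in degree $(m+3)n$.
\item[(T2)] The $3\kappa$-jets at any $c_1n^3+1$ or fewer points of $T$ are independent in degree $n$.
\item[(T3)] A nonzero form of degree $h$ vanishes at fewer than $\dim S_h$ points of $T$.
\end{enumerate}

We assume $d-h\ge(m+4)n$. Consider the forms of degree $d-h$ whose $m$-jet at each $P\in T$ is $g_0$, in coordinates centred at $P$. By (T1), such a form can have an arbitrary $1$-jet at any other given point, and arbitrary terms of degrees $m+1,\dots,m'$ at any given $P\in T$. So a general one, $F_1$, defines a surface $X_1$ that is smooth outside $T$, and its $m'$-jet $g_P$ at each $P\in T$ lies in $Y^\circ$. Our linear system is
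\[Z=\{HF_1;\ H\in S_h\}.\]

Fix a nonzero $z=HF_1\in Z$. Let $B$ be the strict henselization of $S_d$ at $z$, and let $T'=\{P\in T;\ H(P)\ne0\}$.

\begin{lemma}\label{split}
For each $P\in T'$ there is a smooth map $\varphi_P:B\to J$, sending $z$ to $g_P$, such that the germ at $P$ of the family $X_F$ is pulled back from $J$. Its differential at $z$ sends $F$ to the $m'$-jet of $F/H$ at $P$. On the complement of the discriminant in $B$,
\[V=\bigoplus_{P\in T'}\varphi_P^*M\ \oplus\ C\ \oplus\ R,\]
where $C$ is constant and $\rk R=O_m(\delta d^3)$.
\end{lemma}

\begin{proof}
Let $f=F/H$, viewed in the strict henselization $\mathcal O$ of $B\times\A^3$ at $(z,P)$. The algebra $\mathcal O/\Jac(f)^3$ is finite and free over $B$, and the monomials of degree $3\kappa$ vanish in its closed fibre. So the monomials of lower degree span it, and those of degree $6\kappa$ lie in $\mathfrak m_B^2$ times it. Hence $f$ is congruent modulo $\Jac(f)^3$ to a polynomial $\varphi_P(F)$ of degree at most $m'$, which agrees with the $m'$-jet of $f$ modulo $\mathfrak m_B^2$. Now (C) gives the assertions about $\varphi_P$.

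Let $\Psi$ be the complex of nearby cycles on $X_z$ for the geometric generic point of $B$, so that $V=H^2(X_z,\Psi)$. It is constant on the smooth locus. Nearby cycles at an isolated singular point commute with base change \cite[\S6]{Or}, so $H^2(\Psi_P)=\varphi_P^*M$. The composite
\[H^2_{\{P\}}(X_z,\Psi)\to V\to H^2(\Psi_P)\]
is an isomorphism, because a punctured neighbourhood of $P$ has the cohomology of a $3$-sphere. The analogous composite for two different points is zero. Thus $V=\bigoplus\varphi_P^*M\oplus V'$, where $V'$ is the kernel of restriction to the points of $T'$.

Let $X^\circ=X_1\setminus(T\cup\{H=0\})$. The map $H^2_c(X^\circ,\Lambda)\to V$ preserves cup products, and its image consists of invariants lying in $V'$. The map $H^2_c(X^\circ)\to H^2(X_1)$ has cokernel of dimension at most $d^2$, since the curve $X_1\cap\{H=0\}$ has at most $d^2$ components. The cup product on $H^2(X_1)$ is perfect, as $X_1$ is a homology manifold. Write $b_2(d)$ for the second Betti number of a smooth surface of degree $d$. Smoothing $X_1$ shows that $\dim H^2(X_1)\ge b_2(d-h)-n^3\kappa$.

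It follows that $V'$ contains a nondegenerate constant subspace $C$ of rank at least $b_2(d-h)-n^3\kappa-2d^2$. Let $R=V'\cap C^\perp$. By (T3),
\[\rk R\le b_2(d)-b_2(d-h)+\kappa\dim S_h+2d^2.\qedhere\]
\end{proof}

\subsection{The remaining singularities}
We have no description of $R$. We only know that it is a summand of $V$ of small rank, and we exploit this with the Fourier transform \cite{La}.

The \emph{rank} of $\xi\in S_d^\vee$ will mean the rank of the pairing $(G,G')\mapsto\xi(GG')$ on $S_n\times S_{d-n}$. Call a complex on $S_d$ \emph{$t$-short} if its Fourier transform is supported on a closed set of dimension at most $t$ whose points have rank at most $t$. Shortness passes to cones, perverse cohomology sheaves and perverse subquotients. The parameter $t$ adds under tensor products.

\begin{lemma}\label{short}
Let $r'\le r$. Every simple constituent of $j_!V^{\otimes r'}[N]$ is either $32r$-short or has support of codimension at least $2r$.
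\end{lemma}

\begin{proof}
Let $\mathcal A$ be the direct image of $\Lambda$ from the universal surface. Let $\mathcal B$ be the fibre of the map from $\Lambda$ to the direct image of $\Lambda$ from $\{(F,x);\ x\in{\rm Sing}\,X_F\}$. Both incidence varieties are subbundles of $S_d\times\P^3$, so the Fourier transforms are supported on the images of the orthogonal bundles. Thus $\mathcal A$ is $4$-short, $\mathcal B$ is $7$-short, and $\mathcal C=\mathcal A^{\otimes r}\otimes\mathcal B^{\otimes4r}$ is $32r$-short.

On $S_d^\ns$ we have $\mathcal B=\Lambda$. So $j_!V^{\otimes r'}[N]$ is a summand of ${}^pH^{N+2r'}(j_!j^*\mathcal C)$. The kernel of the map from this sheaf to ${}^pH^{N+2r'}(\mathcal C)$ is a quotient of ${}^pH^{N+2r'-1}(\mathcal C|_\Delta)$, where $\Delta$ is the discriminant.

On $\Delta$ the complex $\mathcal B$ lies in degrees $\ge1$, so $\mathcal C|_\Delta$ lies in degrees $\ge4r$. The same then holds for its $!$-restriction to any stratum. Hence its $i$-th perverse cohomology sheaf has support of dimension at most $i-4r$. For $i=N+2r'-1$ this is less than $N-2r$.
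\end{proof}

Say that a complex $K$ on $B$ has \emph{gain} $\gamma$ if the stalk $(DK)_z$ lies in degrees $\ge\gamma-2N$. This property passes to extensions and direct summands. For a local system $E$, the sheaf $j_!E^\vee$ has gain $\gamma$ exactly when $(Rj_*E)_z$ lies in degrees $\ge\gamma$.

For $P\in T'$, choose integers $a_P,b_P$ and put
\[K_P=\varphi_P^*j_!\big(\textstyle\bigwedge^{b_P}M\otimes\Sym^{a_P}M\big)^\vee,\qquad w=\#\{P;\ b_P>a_P\}.\]
By Lemma \ref{local}(b), the stalk $(K_P^*)_z$ lies in degrees $\ge1$ when $b_P>a_P$. By Lemma \ref{local}(c), $SS(K_P)_z$ lies in the space $N_P$ of functionals of the $m$-jet at $P$.

\begin{proposition}\label{gain}
If $\mathcal P$ is a $t$-short perverse sheaf on $S_d$ and $t\le c_1n^3$, then $\bigotimes_{P\in T'}K_P\otimes\mathcal P[-N]$ has gain $w-2t$.
\end{proposition}

\begin{proof}
Let ${\rm Gr}$ be the Grassmannian of subspaces of codimension $t$ in $S_n$. Stratify the support of the Fourier transform of $\mathcal P$ so that each stratum carries a morphism $\xi\mapsto A(\xi)\in{\rm Gr}$ with $\xi(A(\xi)S_{d-n})=0$. Restrict the Fourier transform to a stratum, extend it by zero along the graph in $S_d^\vee\times{\rm Gr}$, and apply the inverse Fourier transform relative to ${\rm Gr}$.

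This exhibits $\mathcal P$ as an iterated extension of direct images of complexes $\mathcal Q$ on $S_d\times{\rm Gr}$. Each $\mathcal Q$ lies in ${}^pD^{\le0}$, has support of dimension at most $N+t$, and is invariant under translation by sections of the bundle $A\cdot S_{d-n}$. As ${\rm Gr}$ is proper, it suffices to show that $D(\bigotimes K_P\otimes\mathcal Q)$ lies in degrees $\ge w-2t-N$ at each point $(z,A)$.

Let $I$ be the set of $P\in T'$ at which all members of $A$ vanish. By (T2), $\#I\le t$. Put $\mathcal Q'=\mathcal Q\otimes\bigotimes_{P\in I}K_P$. We claim that $SS(\mathcal Q')$ at $(z,A)$ lies in a subspace that forms a direct sum with the $N_P$, $P\in T'\setminus I$.

Choose a local section $G$ of the tautological bundle on ${\rm Gr}$ whose value at $A$ vanishes nowhere on $T'\setminus I$. By (T2) and Nakayama's lemma, $S_n\otimes\mathcal O_B$ surjects onto the direct sum over $P\in I$ of the free modules $\mathcal O/\Jac(f)^3$ from the proof of Lemma \ref{split}. By (T2) again, the kernel contains a section $G'$ whose value at $z$ vanishes nowhere on $T'\setminus I$. By (T1), there is a subspace $W\subset S_{d-2n}$ mapping isomorphically onto the $m$-jets at $T'\setminus I$. Near $(z,A,0)$ consider
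\[\tau:B\times{\rm Gr}\times W\to B\times{\rm Gr},\qquad(F,A,y)\mapsto(F+GG'y,A).\]

The pullback of $\mathcal Q$ by $\tau$ is isomorphic to its pullback by the projection, by translation invariance. The same holds for $K_P$ with $P\in I$. Indeed, $K_P$ is determined by the germ of the family at $P$, and by (C) this germ is unchanged when we add $GG'y$.

Take a smooth slice $B_0$ through $(z,A)$ transverse to $GG'W$. Then $\tau$ is \'etale on $B_0\times W$, and there $\tau^*\mathcal Q'$ is pulled back from $B_0$. So $SS(\mathcal Q')$ at $(z,A)$ annihilates $GG'W$. Since $GG'W$ maps isomorphically onto the $m$-jets at $T'\setminus I$, the claim follows.

Repeated use of (B) now gives, near $(z,A)$,
\[D\Big(\bigotimes_{P\in T'}K_P\otimes\mathcal Q\Big)=\bigotimes_{P\in T'\setminus I}K_P^*\otimes D\mathcal Q'.\]
The first factor has stalk in degrees $\ge w-t$. The second lies in ${}^pD^{\ge0}$ and has support of dimension at most $N+t$, so it lies in degrees $\ge-N-t$.
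\end{proof}

\subsection*{Proof of Theorem \ref{vanish}}
We may assume $a\le b\le d^3$. Choose the constants in the following order.
\begin{itemize}
\item Take $m$ so that $\kappa/(m+6)^3>1-\varepsilon/4$.
\item Take $\gamma>0$ so small that $r=\lfloor\gamma d^3\rfloor$ satisfies $32r\le c_1n^3$ and $65r\le\varepsilon d^3/2\kappa$.
\item Take an integer $l$ with $3^{-l}<\gamma/2$.
\item Take $\delta$ so small that, for all nonzero $z\in Z$, we have $(2l+1)\rk R<\gamma d^3/3$ and $\rk(C\oplus R)\le\varepsilon d^3/2$.
\end{itemize}
The last step is possible by Lemma \ref{split} and (T3). None of these choices depends on $p$.

Let $E=\bigwedge^bV\otimes\Sym^aV$. We show that $j_!E^\vee$ has gain $r$ at every nonzero $z\in Z$. By Lemma \ref{split}, it is a direct sum of sheaves
\[\bigotimes_{P\in T'}K_P\otimes j_!\big(\textstyle\bigwedge^{b_0}R\otimes\Sym^{a_0}R\big)^\vee\]
with $\sum_P(b_P-a_P)\ge\varepsilon d^3/2$. Since $b_P\le\kappa$, each summand has $w\ge65r$.

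The degree $a_0$ may be too large for Lemma \ref{short}, and this is why we work modulo $3$. The algebra $\Sym R$ is free over its subalgebra of cubes, which is equivariantly isomorphic to $\Sym R$. Let $\mathrm T^iR$ be the part of degree $i$ in the quotient by the cubes of elements of $R$. It vanishes for $i>2\rk R$. Filtering by powers of the ideal of cubes, we see that $\Sym^{a_0}R$ has a filtration with quotients $\mathrm T^iR\otimes\Sym^kR$, where $i+3k=a_0$.

After $l$ iterations, $\bigwedge^{b_0}R\otimes\Sym^{a_0}R$ is filtered with quotients $\mathbf F(R)$. Here each $\mathbf F$ is a quotient of a tensor power functor of degree
\[r'\le(2l+1)\rk R+3^{-l}d^3\le r.\]
As $R$ is a summand of $V$, the sheaf $j_!\mathbf F(R)^\vee$ is a summand of $j_!\mathbf F(V)^\vee$. The latter is defined on all of $S_d$, and $j_!\mathbf F(V)^\vee[N]$ is a perverse subsheaf of $j_!V^{\otimes r'}[N]$.

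So it is enough to bound the gain of $\bigotimes K_P\otimes\mathcal P[-N]$ for the constituents $\mathcal P$ in Lemma \ref{short}. If $\mathcal P$ is $32r$-short, Proposition \ref{gain} gives gain $w-64r\ge r$. Otherwise $\bigotimes K_P\otimes\mathcal P$ lies in ${}^pD^{\le0}$ and has support of dimension at most $N-2r$, which gives gain $2r$.

Now pass to the projective space $\P(S_d)$. We have shown that $Rj_*E$ lies in degrees $\ge r$ along the linear subspace $\P(Z)$. The complex $Rj_*E[N-1]$ is perverse. By the weak Lefschetz theorem, the map
\[H^i(S_d^\ns/\mathbb G_m,E)\to H^i(\P(Z),Rj_*E)\]
is injective for $i\le\dim\P(Z)$. So the source vanishes for $i<\min(r,\dim\P(Z))$, and this bound is at least $cd^3$. Finally $E$ is the reduction of a free $\Z_3$-local system, so the same vanishing holds over $\Z_3$ and over $\Q_3$. \qed

\section{Averages of coefficients}\label{secdwork}

To use Theorem \ref{vanish} with $q$ fixed, we need to bound the number of Frobenius eigenvalues in the remaining cohomology. It is enough to count them after cancellation. For $a,b\le d^3$ put
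\[s(k)=p^{k(a+b)}\sum_{F\in S_d^\ns(\F_{p^k})}e_b(F)h_a(F)\in\Z.\]
By the trace formula and \cite{De}, $s(k)=\sum_\alpha m_\alpha\alpha^k$, where the $m_\alpha$ are nonzero integers and the $\alpha$ are distinct Weil $p$-numbers of weight $O(d^3)$.

\begin{lemma}\label{total}
There is an absolute constant $C$ such that $\sum|m_\alpha|\le C^{d^3}$.
\end{lemma}

\begin{proof}
Since every $s(k)$ is an integer, the $\alpha$ are algebraic integers. As $\alpha\bar\alpha=p^{O(d^3)}$, their $p$-adic valuations are $O(d^3)$. We will write $s(k)$ in terms of traces of compact operators with few eigenvalues of such valuation. Put $q=p^k$.

First we detect smoothness. For $0\le i\le3$ let $\A^i=\P^i\setminus\P^{i-1}$. Let $I_i(F)$ be the sum of the coefficients of $1,u,\dots,u^{d^3}$ in the inverse of the zeta function of $\A^i\cap{\rm Sing}\,X_F$. If ${\rm Sing}\,X_F$ misses $\P^{i-1}$, then it meets $\A^i$ in at most $d^3$ points. In that case $I_i(F)$ is $1$ or $0$ according as this intersection is empty or not. So $I_0I_1I_2I_3$ is the indicator function of $S_d^\ns$. The numbers $e_b$ and $h_a$ are themselves read off from the zeta function of $X_F$.

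Next, decompose $\P^3$ into tori and detect equations by additive characters. This leads to boundedly many toric exponential sums, in at most $7$ variables, with phases $\sum_iy_ig_i(x)$. The $g_i$ have degree at most $d$ and are linear in $F$ over $\F_p$. Index the monomials $y^\beta x^{\beta'}$ with $|\beta'|\le d|\beta|$ by $v=(\beta,\beta')$, and give them weight $|v|=|\beta|$.

By Dwork's trace formula (see \cite{Bo}), each of our zeta functions is a product of boundedly many factors $\det(1-q^iu\alpha_F)^{\pm1}$, with $i$ bounded and
\[\alpha_F=A(\hat F^{p^{k-1}})\cdots A(\hat F^p)A(\hat F).\]
Here $\hat F$ is the vector of Teichm\"uller lifts of the coefficients of $F$. The entry $A_{v,v'}$ is a homogeneous polynomial of degree $p|v|-|v'|$, whose coefficients have valuation at least $(p|v|-|v'|)/(p-1)$.

Extract coefficients of $u$. Then $s(k)$ becomes a sum of $d^{O(1)}$ terms
\[\pm q^i\sum_{F\in S_d(\F_q)}\tr\mathbf A(\hat F^{p^{k-1}})\cdots\mathbf A(\hat F),\qquad i=O(d^3).\]
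Each $\mathbf A$ is a tensor product of boundedly many exterior and symmetric powers of such matrices $A$, of total degree $O(d^3)$. Its rows are indexed by tuples $\mathbf v$ of multisets of monomials. Its entries satisfy the same degree and valuation conditions with respect to the total weight $|\mathbf v|$.

Split the sum over $F$ into $2^N$ parts according to which coefficients vanish. By orthogonality, the part with $N'$ nonzero coefficients equals $(q-1)^{N'}\tr\mathbf B^k$. The matrix $\mathbf B$ is indexed by pairs $(\mathbf i,\mathbf v)$ with $\mathbf i\in\Z_{\ge0}^{N'}$, and its $((\mathbf i,\mathbf v),(\mathbf i',\mathbf v'))$ entry is the coefficient of $\hat F^{p\mathbf i-\mathbf i'}$ in $\mathbf A_{\mathbf v,\mathbf v'}$. By homogeneity, only pairs with $|\mathbf i|=|\mathbf v|$ contribute to the traces, and we discard the others. After conjugation by a diagonal matrix, the row $(\mathbf i,\mathbf v)$ has valuation at least $|\mathbf v|$.

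Suppose that $\mathbf B$ has $\nu$ eigenvalues of valuation at most $\lambda$. The Newton polygon lies above the Hodge polygon, so the $\nu$ smallest weights have sum at most $\nu\lambda$. Hence $\nu$ is at most twice the number of indices of weight at most $2\lambda$.

For $\lambda=O(d^3)$, there are at most $2^{N+2\lambda}$ choices of $\mathbf i$. The number of multisets with size and weight $O(d^3)$ is at most
\[2^{O(d^3)}\prod_v(1-2^{-1-|v|})^{-1}=2^{O(d^3)},\]
since there are $O(d^3(t+1)^6)$ monomials of weight $t$. So $\nu\le2^{O(d^3)}$. Expanding $(q-1)^{N'}$ and comparing the poles of $\sum_ks(k)u^k$ proves the lemma.
\end{proof}

\subsection*{Proof of Corollary \ref{coeff}}
We may assume $b\le\mu$. Let $\tilde e_b,\tilde h_a$ be the analogous coefficients for the full $H^2(1)$, whose polynomial is $(1-u)L_F(u)$. Then
\[e_b=\sum_{i>b}(-1)^{i-b-1}\tilde e_i,\qquad h_a=\tilde h_a-\tilde h_{a-1}.\]
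By Theorem \ref{vanish}, Poincar\'e duality and \cite{De}, every $\alpha$ satisfies $|\alpha|\le p^{N+a+b-cd^3/2}$. By \cite{Po}, the density of smooth surfaces tends to $\prod_{i=1}^4(1-q^{-i})>1-2/q$. So Lemma \ref{total} gives
\[|\langle e_bh_a\rangle|\le 3C^{d^3}q^{-cd^3/2}.\]
It remains to increase $p_1$ and decrease $c$. \qed

\section{Number of points}\label{secpoints}

Corollary \ref{coeff} would be consistent with every $L_F$ having a few forced zeros at $u=1$. To exclude this we average
\[T_n=\tr\Theta_F^n=q^{-n}\big(\#X_F(\F_{q^n})-q^{2n}-q^n-1\big)\]
for $n$ up to a small multiple of $d^3$. The notation of Section \ref{secdeg} is no longer in force.

\begin{proposition}\label{density}
There are absolute constants $\theta,C>0$ such that, for fixed $x\ge1/\theta$, fixed $q\ge3$, and $\rho=e^{-x/\mu}$,
\[\limsup_{d\to\infty}\ \frac x\mu\sum_{n\ge1}\rho^n\langle T_n\rangle\le\frac12+C\big(xe^{-\theta x}+q^{-1/2}\big).\]
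\end{proposition}

We treat separately the points that lie on surfaces of low degree and those that do not. Probabilities refer to a uniformly random $F\in S_d(\F_q)$. We write $H_\Gamma$ for the Hilbert function of $\Gamma$.

\subsection{Points on surfaces of low degree}

\begin{lemma}\label{irred}
Outside a set of probability $O(q^{-d/200})$, every smooth $X_F$ has the following property. Let $Y$ be an $\F_q$-irreducible surface of degree at most $d/200$, and let $Y'$ be one of its $s$ geometric components. Then the cycle $X_F\cdot Y'$ is either one integral curve or the sum of two integral curves conjugate over $\F_{q^s}$. No curve arises from two different $Y'$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a geometrically integral curve of degree $\delta$, with $\nu$ conjugates. Let $\mathbf\Gamma$ be their union, of degree $\Delta=\nu\delta$. Let $e$ be the least degree of a surface containing $\Gamma$, and let $E$ be the least degree of an $\F_q$-surface containing $\mathbf\Gamma$. Assume that $E\le d/200$ and that $\mathbf\Gamma$ lies on some smooth surface of degree $d$. Then $\Delta\le Ed$.

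We first bound the probability $q^{-H_{\mathbf\Gamma}(d)}$ that $\mathbf\Gamma\subset X_F$. Let $t\le d$ be the least degree of a form vanishing on $\mathbf\Gamma$ that is not a multiple of the chosen form of degree $E$. Then $H_{\mathbf\Gamma}(t-1)\ge E(t-E)^2/2$. A general plane section of $\mathbf\Gamma$ consists of $\Delta$ points in a complete intersection of type $(E,t)$. So $H_{\mathbf\Gamma}$ increases by at least $\Delta$ at each degree $\ge t+E$. Minimizing over $t$,
\begin{equation}\label{hilb}
H_{\mathbf\Gamma}(d)\ge\tfrac12E(t-E)^2+\Delta(d-t-E)\ge\Delta\big(d-2E-\Delta/2E\big).
\end{equation}

Next we count the curves. Put $Q=q^\nu$. A surface $Y'$ of degree $e$ containing $\Gamma$ can be chosen over $\F_Q$, and it is geometrically irreducible. By minimality, $\binom{e+2}3=H_\Gamma(e-1)\le\delta e$. So there are at most $Q^{4\delta e}$ choices of $Y'$. At most $e^2$ curves lie in the singular locus of $Y'$.

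Consider the strict transforms of the other curves of degree $\delta$ on the minimal resolution of the normalization of $Y'$. Let $\mathsf h$ be the hyperplane class. The canonical class is $(e-4)\mathsf h$ minus an effective divisor lying over the singular locus. By adjunction, $\Gamma^2\ge-2-(e-4)\delta$. So the class $\Gamma_0=\Gamma-(\delta/e)\mathsf h$ satisfies $-\Gamma_0^2\le\delta^2/e+e\delta$.

Given eleven such curves, the Hodge index theorem says that the sum of their classes $\Gamma_0$ has nonpositive square. Hence two of the curves have intersection number less than
\[r=\lceil1.1\,\delta^2/e+e\delta+\sqrt d\,\rceil.\]
So a smooth point of $Y'$ of exact degree $r$ over $\F_Q$ lies on at most ten of the curves defined over $\F_Q$. By the Weil bound, each such curve contains at least $Q^r/2$ of these points when $d$ is large. As $\#Y'(\F_{Q^r})\le2eQ^{2r}$, there are $O(eQ^r)$ curves.

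Combine this count with \eqref{hilb}. The expected number of $\Gamma\subset X_F$ with given $(\delta,\nu,e,E)$ is at most $d^{O(1)}q^{-\Delta\sigma}$, where
\[\sigma=d-\Delta/2E-1.1\,\delta/e-7E-\sqrt d-1.\]
There are $d^{O(1)}$ such quadruples. So, outside a set of the stated probability, every $\Gamma\subset X_F$ with $E\le d/200$ satisfies
\begin{equation}\label{big}
1.1\,\delta/e+\Delta/2E>0.95\,d.
\end{equation}
Since $\Delta\le Ed$, this implies $\delta>0.4\,ed$.

Now let $\Gamma\subset X_F\cap Y'$, with $Y$ and $Y'$ as in the statement. If a minimal surface through $\Gamma$ were different from $Y'$, B\'ezout's theorem would give $\delta\le ed/200$. Hence $Y'$ is determined by $\Gamma$, and $e=\deg Y'$ and $E=se$. The cycle $X_F\cdot Y'$ has degree $ed$, so it has at most two components counted with multiplicity. Suppose that there are two and that they are not interchanged over $\F_{q^s}$. Then one of them has $\nu=s$ and $\delta\le ed/2$. The left side of \eqref{big} is then at most $0.8\,d$, a contradiction.
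\end{proof}

\subsection{The other points}

\begin{lemma}\label{indep}
Let $P$ be a closed point of degree $n$ that lies on no $\F_q$-surface of degree at most $E$. Put $t=(E+1)\big(\lfloor n/\binom{E+3}3\rfloor+1\big)$. Then $P$ imposes independent conditions on forms of degree $3t$.
\end{lemma}

\begin{proof}
Suppose that $P$ lies on a positive-dimensional $\F_q$-irreducible component $\Gamma$ of the base locus of the forms of degree $t$ vanishing at $P$. Then $H_\Gamma(t)\le n$, while $H_\Gamma(E)=\binom{E+3}3$.

Let $G$ be a product of $E+1$ general linear forms. By B\'ezout's theorem, a form of degree $E$ vanishing on $\Gamma\cap\{G=0\}$ vanishes on $\Gamma$. Therefore $H_\Gamma(i+E+1)\ge H_\Gamma(i)+H_\Gamma(E)$ for all $i\ge0$. This gives $H_\Gamma(t)>n$, a contradiction.

So, in a suitable affine chart over $\overline\F_q$, the geometric points of $P$ are isolated common zeros of three polynomials $f_i$ of degree at most $t$. Write $f_i(x)-f_i(y)=\sum_ka_{ik}(x,y)(x_k-y_k)$. The determinant $\beta=\det(a_{ik})$ has degree at most $3t-3$ in $x$.

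Let $O$ be the local algebra of an isolated zero. The image of $\beta$ in $O\otimes O$ is a nondegenerate tensor \cite{ScS}. For any other zero $x'$, the image of $\beta(x',y)$ in $O$ is zero, since it is killed by every $x'_k-y_k$. Applying a suitable linear functional on $O$ to the variable $y$ gives a polynomial of degree at most $3t-3$ that equals $1$ at the given zero and $0$ at all the others.
\end{proof}

\subsection*{Proof of Proposition \ref{density}}
Let $\mathsf L=\lfloor\theta\mu\rfloor$. For $|\lambda|=1$ we have the majorant
\[\sum_{n\in\Z}\rho^{|n|}\lambda^n=\frac{1-\rho^2}{|1-\rho\lambda|^2}\le\frac{1-\rho^2}{|1-\rho\lambda|^2}\cdot\frac{|1-\rho^{\mathsf L}\lambda^{\mathsf L}|^2}{(1-\rho^{\mathsf L})^2}=\sum_{|n|<\mathsf L}w_{|n|}\lambda^n,\]
where $w_n=(\rho^n-\rho^{2\mathsf L-n})/(1-\rho^{\mathsf L})^2$ is positive and decreasing in $n$. Summing over the eigenvalues of $\Theta_F$,
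\begin{equation}\label{major}
\frac x\mu\sum_{n\ge1}\rho^nT_n\le O(xe^{-\theta x})+\frac x\mu\sum_{1\le n<\mathsf L}w_nT_n.
\end{equation}
The left side is $O(\mu)$. So we may average over the set $\mathcal G$ of smooth $F$ satisfying Lemma \ref{irred}. This set has probability at least $1-2/q$ for large $d$.

For an $\F_q$-irreducible surface $Y$ with $s$ geometric components, let $n_Y$ be the least multiple of $2s$ that is at least $\max(\sqrt d,100(\deg Y)^3)$. Let $\mathcal Y_n$ be the union of the $Y$ with $n_Y<n$. There are $O(q^{n/25})$ of them. If $\theta$ is small and $n<\mathsf L$, they all have degree at most $d/200$.

Consider the sum
\[q^{-n}\sum_{\deg P=n}n\,\big(\mathbf 1_{F(P)=0}-q^{-n}\big)\]
over the closed points of $\P^3$ of degree $n$. Let $T_n'$ be its part over $P\in\mathcal Y_n$, and let $T_n''$ be the rest. By Deligne's bound, the points of $X_F$ over proper subfields of $\F_{q^n}$ number $\mathbf 1_{2|n}q^n+O(d^3q^{2n/3})$. Trivially they number $O(q^{3n/2})$. So
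\[T_n=\mathbf 1_{2|n}+T'_n+T''_n+O\big(\min(d^3q^{-n/3},q^{n/2})\big).\]
The error terms have sum $o(\mu)$. The terms $\mathbf 1_{2|n}$ contribute at most $\frac12+O(e^{-\theta x})+o(1)$ to \eqref{major}.

For $T_n'$ we apply the Lang--Weil estimate to each $Y$ and each $X_F\cap Y$. Its constants are polynomial in the degree \cite{CM}. By Lemma \ref{irred}, distinct $Y$ meet $X_F$ in curves with no common component. Points on two of the $Y$, and points in subfields, are negligible, because there are only $O(q^{2n/25})$ pairs and $n>\sqrt d$. The main terms cancel when $X_F\cdot Y'$ is integral. We obtain
\[T'_n=\sum_{Y}s\,\big(2\cdot\mathbf 1_{2s|n}-\mathbf 1_{s|n}\big)+O(q^{-n/3}),\]
where the sum is over the $Y$ with $n_Y<n$ for which $X_F\cdot Y'$ is a conjugate pair. For a fixed $Y$, the nonzero terms alternate in sign and begin with $-s$ at $n=n_Y+s$. Since $w_n$ decreases, $\sum w_nT_n'\le O(1)$ on $\mathcal G$.

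Now let $P\notin\mathcal Y_n$ have degree $n<\mathsf L$. We claim that $P$ imposes independent conditions in degree $\lfloor d/3\rfloor$. This is automatic if $n\le d/3$. Otherwise Lemma \ref{indep} applies with $E=\lfloor(n/200)^{1/3}\rfloor$ and gives $t=O(n^{1/3})$, which suffices when $\theta$ is small.

The ideal of such a point is generated in degrees at most $d/3+1$. So any two of these points together impose independent conditions in degree $d$. The events $F(P)=0$ are therefore pairwise independent, with probabilities $q^{-\deg P}$. It follows that the $T_n''$ are uncorrelated, with mean zero and variance at most $2n$.

Thus $\frac x\mu\sum w_nT''_n$ has mean zero and variance $O(1)$ on $S_d(\F_q)$. By the Cauchy--Schwarz inequality on the complement of $\mathcal G$, its mean on $\mathcal G$ is $O(q^{-1/2})$. \qed

\section{Nonvanishing}\label{secnv}

We now prove Theorem \ref{main}. Moments of $L_F(1)$ could be dominated by rare surfaces, so we work with bounded ratios instead.

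Fix $x\ge1/\theta$ with $Cxe^{-\theta x}\le0.04$, where $\theta$ and $C$ are as in Proposition \ref{density}, and put $\varepsilon=0.04/x$. Choose $p_0$ so that Corollary \ref{coeff} applies to this $\varepsilon$ and $Cp_0^{-1/2}\le0.04$. Let $\rho=e^{-x/\mu}$ and $K=\lceil\varepsilon d^3\rceil$, and define
\[g(z)=z^K\left\langle\frac{L_F(\rho/z)}{L_F(\rho z)}\right\rangle=\sum_{a,b}(-1)^b\langle e_bh_a\rangle\rho^{a+b}z^{K+a-b}=\sum_{k\in\Z}g_kz^k.\]
The $g_k$ are real and $g(1)=1$. For $|z|=1$ the numerator and denominator are complex conjugates, so $|g(z)|\le1$.

A negative power of $z$ comes only from terms with $b-a>K$ and $b\le\mu$. By Corollary \ref{coeff},
\begin{equation}\label{hardy}
\sum_{k<0}|k||g_k|=o(1).
\end{equation}
Also $g'(1)=K+2\sum_n\rho^n\langle T_n\rangle$. Since $(1-\rho)/(1+\rho)\sim x/2\mu$, Proposition \ref{density} gives
\begin{equation}\label{slope}
\frac{1-\rho}{1+\rho}\,g'(1)\le0.02+0.5+0.08+o(1)=0.6+o(1).
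\end{equation}

Write $(1-g(z))/(1-z)=\sum_iu_iz^i$. On the unit circle, $|1-g|^2\le2-2\,{\rm Re}\,g$. The mean of $|1-z^k|^2/|1-z|^2$ over the circle is $|k|$. Hence, by \eqref{hardy},
\[\sum_iu_i^2\le\sum_k|k|g_k=g'(1)+o(1).\]
For $i\ge0$ we have $u_i=\sum_{k>i}g_k$. Using \eqref{hardy} again, together with $\rho^{-\mu}=e^x$, we get
\[1-g(\rho)=(1-\rho)\sum_{i\ge0}u_i\rho^i+o(1).\]
By the Cauchy--Schwarz inequality and \eqref{slope},
\[\big(1-g(\rho)\big)^2\le\frac{1-\rho}{1+\rho}\,g'(1)+o(1)\le0.6+o(1).\]
So, for large $d$,
\[\rho^K\left\langle\frac{L_F(1)}{L_F(\rho^2)}\right\rangle=g(\rho)\ge\frac15.\]

Finally, for $|\lambda|=1$ we have $|1-\rho^2\lambda|^2=(1-\rho^2)^2+\rho^2|1-\lambda|^2$. Therefore $|L_F(1)/L_F(\rho^2)|\le\rho^{-\mu}=e^x$ for every smooth $F$. The proportion of $F$ with $L_F(1)\ne0$ is thus at least $c_0=e^{-x}/5$, which proves Theorem \ref{main}. \qed

\end{document}
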